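\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\def\p{\partial}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\K{\mathcal K}
\def\NN{\mathcal N}
\def\UU{\mathcal U}
\def\DD{\mathcal D}
\def\II{\mathcal I}
\def\e{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Control of critical and supercritical waves]{Exact controllability of energy critical and supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study semilinear wave equations on three dimensional domains under the geometric control condition. We prove that the defocusing quintic equation can be steered between any two finite energy states, in a time that does not depend on them. For polynomial nonlinearities of any higher odd degree we prove the same for $H^2\times H^1$ states, unless one of them forces a blow-up in its half of the time interval. The proofs combine random superpositions of short pulses with the approximation of the Hilbert Uniqueness Method by spacetime finite elements.
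\end{abstract}
\maketitle

\section{Introduction}

We study exact controllability of wave equations with large data and an energy critical or supercritical nonlinearity. Fix $T>0$, a smooth bounded domain $\Omega\subset\R^3$ and a relatively open set $\omega\subset\overline\Omega$, and put
\[
M=(0,T)\times\Omega,\qquad \Gamma=(0,T)\times\p\Omega,\qquad \Box=\p_t^2-\Delta .
\]
Let $f$ be a real polynomial of odd degree $p\ge5$ with $f(0)=0$. Given two states $(u_0,u_1)$ and $(z_0,z_1)$, the problem is to find $g$, vanishing outside $(0,T)\times\omega$, such that the solution of
\begin{equation}\label{nlw}
\begin{cases}
\Box u+f(u)=g,\\
u|_\Gamma=0,\\
u|_{t=0}=u_0,\ \p_tu|_{t=0}=u_1,
\end{cases}
\end{equation}
exists on $[0,T]$ and satisfies
\begin{equation}\label{target}
u|_{t=T}=z_0,\quad \p_tu|_{t=T}=z_1 .
\end{equation}

Throughout the paper we impose the geometric control condition of \cite{BLR}:
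\begin{itemize}
\item[(A)] No line has contact of infinite order with $\p\Omega$, and there is $T_0<T$ such that every generalized ray of length $T_0$ meets $\omega$.
\end{itemize}
Generalized rays are the spatial projections of generalized bicharacteristics. They have unit speed, are straight in $\Omega$, and reflect or glide at $\p\Omega$.

Our first result concerns the critical nonlinearity $f(u)=u^5$. We show that \eqref{nlw}--\eqref{target} has a solution with $g\in L^2(M)$ for \emph{all} pairs of states in $H^1_0(\Omega)\times L^2(\Omega)$. Thus the control time is the one known for the linear equation, whatever the size of the data. This is Theorem \ref{th_crit}.

Our second result concerns arbitrary $p$, either sign of the leading coefficient, and states in $(H^2(\Omega)\cap H^1_0(\Omega))\times H^1_0(\Omega)$. Now a solution may blow up before any control can influence it. For \eqref{nlw}--\eqref{target} to be solvable it is plainly necessary that some controlled solution leaves $(u_0,u_1)$ and exists on $[0,T/2]$, and that some controlled solution exists on $[T/2,T]$ and arrives at $(z_0,z_1)$. We show that this is also sufficient, although the two solutions are unrelated at $T/2$. In particular, any two steady states can be joined. Moreover, a state whose uncontrolled evolution lasts longer than $T_0/2$ can be brought to rest at time $T$, even if it would blow up soon afterwards. These statements are contained in Theorem \ref{th_main}.

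Let us sketch the argument. We glue the two solutions together, which leaves a large residual in a thin time slab. To cancel it we send from $\omega$ a sparse random cloud $W$ of tall pulses, arranged so that the mean of $W^p$ is a prescribed source and the means of the lower powers are small. The fluctuations around these means are not small in $L^2(M)$, and we remove them by the Hilbert Uniqueness Method (HUM) for $\Box$. The resulting correction is not small in the energy norm. For $p\ge5$ this is the central difficulty, since the nonlinearity is not a compact perturbation in the energy space, and the correction might focus.

We resolve it by randomness, combined with HUM regularity and finite element interpolation, two tools used in the numerical analysis of Burman, Feizmohammadi, M\"unch and Oksanen \cite{BFMO}. As the HUM control is as smooth as the data, the controlled wave is captured to high order by finite elements on a spacetime mesh, and no observability estimate is needed other than that for $\Box$ itself. In our setting this reduces the supremum of the correction to polynomially many degrees of freedom. Each of them is a linear functional of the fluctuation, and is small by a martingale inequality. No description of the HUM operator near gliding rays or caustics is required. A spacetime finite element space serves a second time, as a substitute for observability of the linearized equation.

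\subsection{Literature}

For nonlinearities that exceed linear growth by a power of the logarithm, controllability in a time independent of the data follows from a fixed point argument and bounds for the observability constant. We refer to Zuazua \cite{Z93} for one dimension, where blow-up is also shown to be an obstruction, and to \cite{FYZ} for higher dimensions. The problem of faster growth is discussed in \cite{ZZ,Coron}.

Dehman, Lebeau and Zuazua \cite{DLZ} treat defocusing subcritical powers by stabilization followed by local control, in a time that depends on the data. This approach is extended in \cite{JL}, and recent progress on the unique continuation that it requires is described in \cite{LL}. Dehman and Lebeau \cite{DL} obtain the time in (A) for subcritical powers and data with a small low frequency part. We also mention the control of one dimensional equations along paths of steady states \cite{CT}, and the local control of subcritical equations near trajectories that are analytic in time \cite{Perrin}. For general smooth time dependent potentials, geometric control does not imply observability \cite{LLZ}.

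The closest earlier result for $p=5$ is due to Laurent \cite{Laurent}. It applies on closed manifolds, to data that are bounded in energy and small in $L^2\times H^{-1}$, under a strengthening of (A) that involves the refocusing of geodesics. Theorem \ref{th_crit} needs neither the smallness nor the stronger condition, and it allows a boundary. For supercritical powers we know of no earlier result of comparable scope for large data.

Several further tools come from elsewhere. Enlarging the space of available forces step by step through the nonlinearity is the method of Agrachev and Sarychev \cite{AS}. See \cite{Shirikyan} for its combination with a fixed point theorem, and \cite{BDP} for saturation by a theorem of Stone--Weierstrass type. The creation of a mean field by oscillations is known as rectification \cite{JMR}, and interacting waves act as artificial sources in \cite{KLU}. Sparse oscillations are used to separate different moments in convex integration \cite{BV}. Our beams are a forced variant of Gaussian beams \cite{Ralston}. Finally, improving a first correction by randomness, and treating the smoother remainder deterministically, goes back to Bourgain \cite{Bourgain} and, for supercritical waves, to Burq and Tzvetkov \cite{BT}.

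\section{Attainable sources}

\subsection{Notations}

The state of $u$ at time $t$ is $(u(t),\p_tu(t))$, and $\nabla^lu$ is the tensor of its spacetime derivatives of order $l$. We write $L^aL^b=L^a(0,T;L^b(\Omega))$ and
\[
X^k=\Big\{u\in\bigcap_{j=0}^kC^j([0,T];H^{k-j}(\Omega)):u|_\Gamma=0\Big\},\qquad Y^s=H^s(0,T;L^2(\Omega)),
\]
for $k=1,2$ and $0\le s\le1$. The functions in $Y^s$ that vanish outside $(0,T)\times\omega$ form the space $Y^s_\omega$.

Fix $s\in(\frac12,\frac8{15})$. We treat two cases in parallel:
\begin{itemize}
\item[(C)] $p=5$, $X=X^1\cap L^5L^{10}$, $Y=L^1L^2$, $Z=L^{9/2}L^9$, and controls lie in $Y^0_\omega$.
\item[(S)] $p\ge5$, $X=X^2$, $Y=Y^s$, $Z=C(\overline M)\cap H^{3/2}(M)$, and controls lie in $Y^1_\omega$.
\end{itemize}
In both cases $X^2\subset X\subset Z$ and $Y^1\subset Y$. A \emph{trajectory} is a function $u\in X$ such that $\Box u+f(u)$ is a control, and trajectories on compact subintervals of $[0,T]$ are defined likewise. By the usual contraction argument, based on \eqref{strichartz}--\eqref{energy2} below, a trajectory is determined by its control and one state, and it can be continued slightly past the ends of its interval.

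Let $f_j=f^{(j)}/j!$ for $1\le j\le p$, so that $f_p$ is a nonzero constant. In case (C) the maps $u\mapsto f_j(u)$ are continuous from $Z$ to $L^{9/8}L^{9/4}\subset Y$. In case (S) they are continuous on $Z$, which is a Banach algebra contained in $Y^1$.

We denote by $\K$ the HUM solution operator of Lemma \ref{lem_hum}. Thus $\K R$ has zero state at $t=0$ and $t=T$, and $\Box\K R-R$ vanishes outside $(0,T)\times\omega$.

\subsection{Trial functions}

Let $\mathcal X$ be the space of $U\in X^2$ that have zero state at $t=0,T$ and satisfy $\Box U\in Y^1$, with the graph norm. Adding $U$ to $u$ changes the residual by
\[
\DD(u,U)=\Box U+f(u+U)-f(u)=\Box U+\sum_{j=1}^pf_j(u)U^j .
\]
The map $\DD:Z\times\mathcal X\to Y$ is continuous, and
\begin{equation}\label{cocycle}
\DD(u,U+U')=\DD(u,U)+\DD(u+U,U').
\end{equation}
We call $G\in Y$ \emph{attainable} if for every compact $\mathcal C\subset Z\times\R$ and every $\delta>0$ there are continuous maps $U:\mathcal C\to\mathcal X$ and $g:\mathcal C\to Y^1_\omega$ such that
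\[
\norm{\DD(u,U(u,c))-cG-g(u,c)}_Y\le\delta\quad\text{for all }(u,c)\in\mathcal C .
\]
The set of attainable sources is denoted by $\NN$.

\begin{lemma}\label{lem_compose}
Let $\mathcal C$ be a compact metric space and let $u:\mathcal C\to Z$ be continuous. Let $G=\sum_{i=1}^dc_iG_i$ with $c_i\in C(\mathcal C)$ and $G_i\in\NN$. For every $\delta>0$ there are continuous $U:\mathcal C\to\mathcal X$ and $g:\mathcal C\to Y^1_\omega$ with $\norm{\DD(u,U)-G-g}_Y\le\delta$ on $\mathcal C$. Moreover, $\NN$ is a closed subspace of $Y$ that contains $Y^1_\omega$.
\end{lemma}
\begin{proof}
Having chosen $U_1,\dots,U_{i-1}$, we obtain $U_i$ and $g_i$ by applying the definition to $G_i$, to the tolerance $\delta/d$, and to the image of $\mathcal C$ under $(u+U_1+\dots+U_{i-1},c_i)$. By \eqref{cocycle}, the sums $U=\sum U_i$ and $g=\sum g_i$ have the required property. In particular, $\NN$ is a subspace. It is closed because $c$ is bounded on compact sets. For $G\in Y^1_\omega$ we take $U=0$ and $g=-cG$.
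\end{proof}

We need a variant of $\NN$ that is closed in $L^2$. Given $I=[t_-,t_+]\subset(0,T)$, fix $\tau_0>0$ with $I+[-\tau_0,\tau_0]\subset(0,T)$. Functions on $I\times\Omega$ are extended by zero, and $*$ is convolution in time. We set
\[
\NN_I=\{G\in L^2(I\times\Omega):\kappa*G\in\NN\text{ for all }\kappa\in C_0^\infty(-\tau_0,\tau_0)\}.
\]
As $G\mapsto\kappa*G$ is bounded from $L^2$ to $Y^1$, this is a closed subspace of $L^2(I\times\Omega)$, and it contains $L^2(I\times\omega)$. Letting $\kappa$ tend to a Dirac mass gives
\begin{equation}\label{shift}
G(\cdot-\tau)\in\NN\quad\text{for all }G\in\NN_I\cap Y^1\text{ and }|\tau|<\tau_0 .
\end{equation}

\section{Random superpositions of pulses}

For each large $\lambda$, let $P=P_\lambda$ be a random real function in $C^\infty(\overline M)$ that is supported in $I\times\overline\Omega$ and vanishes on $\Gamma$. We say that these \emph{pulses generate} $G\in L^2(I\times\Omega)$ if the following conditions hold, with deterministic constants independent of $\lambda$.
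\begin{itemize}
\item[(P1)] For every $l\ge0$ we have $|\nabla^lP|\lesssim\lambda^l$ and $\E|\nabla^lP|\lesssim\lambda^{l-2}$ on $M$. Also $\norm P_{L^1(M)}\lesssim\lambda^{-2}$.
\item[(P2)] The distance in $Y^1$ from $\Box P$ to $\NN_I\cap Y^1$ is $O(\lambda^{-3})$.
\item[(P3)] $\lambda^2\,\E P^p\to G$ in $L^2(M)$ as $\lambda\to\infty$.
\end{itemize}
We assume (P1)--(P3) in this section, and show that $G\in\NN_I$.

Fix a probability density $\kappa\in C_0^\infty(-\tau_0,\tau_0)$ and a number $A\ge1$. Let $P_1,P_2,\dots$ be independent copies of $P(t-\tau,x)$, where $\tau$ has density $\kappa$ and is independent of $P$. They satisfy (P1). We define
\[
N=\lfloor A^{-p}\lambda^2\rfloor,\qquad W=A\sum_{i=1}^NP_i,\qquad R_j=W^j-\E W^j,\quad 1\le j\le p .
\]
Note that $W\in\mathcal X$ and that $R_j$ vanishes near $t=0,T$.

\subsection{Mean and fluctuations}

\begin{lemma}\label{lem_mean}
There is $C>0$, independent of $A$, such that
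\[
\limsup_{\lambda\to\infty}\Big(\sum_{j=1}^{p-1}\sum_{l=0}^1\norm{\p_t^l\E W^j}_{L^\infty(M)}+\norm{\E W^p-\kappa*G}_{Y^1}\Big)\le\frac CA .
\]
\end{lemma}
\begin{proof}
We have $\E P_1^l=\kappa*\E P^l$. By (P1), this function and its time derivative are $O(\lambda^{-2})$ for $1\le l\le p$. Independence gives
\[
\E W^j=A^j\sum_{\pi}N(N-1)\cdots(N-|\pi|+1)\prod_{B\in\pi}\E P_1^{|B|},
\]
where $\pi$ runs over the partitions of $\{1,\dots,j\}$. The term indexed by $\pi$ and its time derivative are $O(A^{j-p|\pi|})$. This is $O(1/A)$ unless $j=p$ and $|\pi|=1$. The remaining term is $A^pN\,\kappa*\E P^p$, and it converges to $\kappa*G$ in $Y^1$ by (P3).
\end{proof}

From now on constants may depend on $A$. For a random variable $\Xi$ we write $\Xi\prec\lambda^a$ if $\mathbb P(|\Xi|>\lambda^{a+\delta})=O(\lambda^{-D})$ for all $\delta,D>0$. Such bounds can be added and multiplied. If they hold uniformly for polynomially many variables, then they hold for the maximum.

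\begin{lemma}\label{lem_fluct}
For all $l\ge0$ there holds
\begin{equation}\label{sup_bounds}
\norm{\nabla^lW}_{L^\infty(M)}+\norm{\nabla^lR_j}_{L^\infty(M)}\prec\lambda^l,\qquad \E\norm{R_j}_{L^{18}(M)}\lesssim1 .
\end{equation}
Moreover, uniformly for deterministic $\phi$ in the unit ball of $L^2(M)$,
\begin{equation}\label{conc}
(R_j,\phi)_{L^2(M)}\prec\lambda^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
At a fixed point, $\Sigma=\lambda^{-l}\sum_i|\nabla^lP_i|$ is a sum of independent, nonnegative and uniformly bounded variables, and $\E\Sigma\lesssim1$. Hence $\E e^\Sigma\lesssim1$. It follows that all moments of $\lambda^{-l}|\nabla^lW|$ are bounded. This gives the second bound in \eqref{sup_bounds}, and also $|\nabla^l\E W^j|\lesssim\lambda^l$. As $|\nabla^{l+1}W|\lesssim\lambda^{l+3}$ surely, a union bound over a $\lambda^{-3}$-net of $M$ gives the first bound.

Let us turn to \eqref{conc}. Put $\Xi=(W^j,\phi)$, $W_i=W-AP_i$ and
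\[
b_i=\int_M|P_i||\phi|,\qquad \Lambda_i=(1+\norm{W_i}_{L^\infty(M)})^{j-1}.
\]
Then $|\Xi-(W_i^j,\phi)|\lesssim\Lambda_ib_i$, and $W_i$ is independent of $P_i$. Let $\E_i$ be the conditional expectation given $P_1,\dots,P_i$. The martingale differences $d_i=\E_i\Xi-\E_{i-1}\Xi$ therefore satisfy
\[
|d_i|\lesssim(b_i+\E b_i)\,\E_{i-1}\Lambda_i .
\]
Since $b_i^2\le\norm{P_i}_{L^1}\int|P_i||\phi|^2$, condition (P1) gives $b_i\lesssim\lambda^{-1}$ and $\E b_i^2\lesssim\lambda^{-4}$. Write $\norm\cdot_r$ for the norm of $L^r(\mathbb P)$, where $2\le r<\infty$. The first part of the proof applies to $W_i$, and $\Lambda_i$ is surely bounded by a power of $\lambda$. Thus $\norm{\Lambda_i}_r\lesssim\lambda^\delta$ for every $\delta>0$. The Burkholder--Rosenthal inequality \cite{Burkholder} now yields
\begin{align*}
\norm{\Xi-\E\Xi}_r
&\lesssim\Big\|\sum_i\E_{i-1}|d_i|^2\Big\|_{r/2}^{1/2}+\Big(\sum_i\norm{d_i}_r^r\Big)^{1/r}\\
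&\lesssim\lambda^\delta\big(N^{1/2}\lambda^{-2}+N^{1/r}\lambda^{-1}\big)\lesssim\lambda^{-1+\delta+2/r}.
\end{align*}
As $r$ and $\delta$ are arbitrary, Markov's inequality gives \eqref{conc}.
\end{proof}

\subsection{Discretization}

Fix an open cube $Q\supset\overline M$ in $\R^4$, and regard it also as a torus with Fourier basis $e_l$, $l\in\mathbb Z^4$. Let $\mathcal A_\lambda$ be the set of real trigonometric polynomials
\[
a=\sum_{|l|\le\lambda^{2/5}}\hat a_le_l\quad\text{with}\quad\norm a_{H^{3/2}}\le1 .
\]
The next lemma says that the HUM correction of the fluctuations does not focus. The uniformity in $a$ matters, as $a$ will depend on the unknown solution.

\begin{lemma}\label{lem_nofocus}
Write $w_a=\K(aR_j)$. Then
\[
\sup_{a\in\mathcal A_\lambda}\norm{w_a}_{H^1(M)}\prec1,\quad
\sup_{a\in\mathcal A_\lambda}\norm{w_a}_{L^2(M)}\prec\lambda^{-8/15},\quad
\sup_{a\in\mathcal A_\lambda}\norm{w_a}_{L^\infty(M)}\prec\lambda^{-1/10}.
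\]
\end{lemma}
\begin{proof}
We have $\norm a_{H^k}\lesssim\lambda^k$ on $\mathcal A_\lambda$. Hence \eqref{sup_bounds} and the regularity estimate \eqref{hum_reg} for the HUM operator imply
\begin{equation}\label{w_smooth}
\sup_a\norm{w_a}_{H^{k+1}(M)}\prec\lambda^k,\qquad k\ge0 .
\end{equation}
We extend $w_a$ to $Q$ by reflections of high order, first in $x$ and then in $t$. This extension is linear, and bounded in $H^1$, $H^5$ and $L^\infty_tL^6_x$.

Let $\lambda^{-2}\le h\le1$, and let $\mathcal T_h$ be a mesh of $Q$ by congruent cubes of side comparable to $h$. Let $\pi_h$ be the $L^2$-projection onto the discontinuous piecewise polynomials of degree four. The Bramble--Hilbert lemma gives
\begin{equation}\label{interp}
\norm{w-\pi_hw}_{L^2(Q)}\lesssim h\norm w_{H^1(Q)},\qquad
\norm{w-\pi_hw}_{L^\infty(Q)}\lesssim h^3\norm w_{H^5(Q)} .
\end{equation}
The norm $\norm{\pi_hw}_{L^\infty}$ is bounded by a constant times the largest of $O(h^{-4})$ degrees of freedom $\ell(w)=h^{-4}\int_Kw\varphi$. Here $K\in\mathcal T_h$, and $\varphi$ is one of finitely many uniformly bounded shape functions. H\"older's inequality, the embedding $H^1(\Omega)\subset L^6(\Omega)$ and Lemma \ref{lem_hum} give
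\[
|\ell(\K R)|\lesssim h^{-1/2}\norm{\K R}_{L^\infty L^6}\lesssim h^{-1/2}\norm R_{L^2(M)} .
\]
Thus $R\mapsto\ell(\K(e_lR))$ is a deterministic functional on $L^2(M)$ of norm $O(h^{-1/2})$. By \eqref{conc},
\[
\max_\ell\max_{|l|\le\lambda^{2/5}}|\ell(\K(e_lR_j))|\prec h^{-1/2}\lambda^{-1}.
\]
On $\mathcal A_\lambda$, the Cauchy--Schwarz inequality gives
\[
\sum_l|\hat a_l|\lesssim\Big(\sum_{|l|\le\lambda^{2/5}}(1+|l|)^{-3}\Big)^{1/2}\lesssim\lambda^{1/5}.
\]
Therefore $\sup_a\norm{\pi_hw_a}_{L^\infty}\prec h^{-1/2}\lambda^{-4/5}$. Combining this with \eqref{w_smooth} and \eqref{interp}, we get
\[
\sup_a\norm{w_a}_{L^2}\prec h^{-1/2}\lambda^{-4/5}+h,\qquad
\sup_a\norm{w_a}_{L^\infty}\prec h^{-1/2}\lambda^{-4/5}+h^3\lambda^4 .
\]
We take $h=\lambda^{-8/15}$ in the first estimate and $h=\lambda^{-7/5}$ in the second.
\end{proof}

\subsection{Error estimates}

\begin{proposition}\label{prop_pulses}
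If $G$ is generated by pulses, then $G\in\NN_I$.
\end{proposition}
\begin{proof}
Probability densities span $C_0^\infty(-\tau_0,\tau_0)$, so it is enough to prove that $\kappa*G\in\NN$. Fix a compact $\mathcal C\subset Z\times\R$ and $\delta>0$. All bounds below refer to the supremum over $(u,c)\in\mathcal C$. As $p$ is odd, the equation $f_p\sigma^p=c$ defines a continuous real function $\sigma$ of $c$.

We will choose trigonometric polynomials $a_j$ that approximate $f_j(u)$, depend continuously on $u$, and belong to a fixed multiple of $\mathcal A_\lambda$ for large $\lambda$. Given these, set
\[
w=-\sum_{j=1}^p\sigma^j\K(a_jR_j)\in\mathcal X,\qquad g=\Box w+\sum_{j=1}^p\sigma^ja_jR_j\in Y^1_\omega .
\]
Both depend continuously on $(u,c)$, and $w$ obeys the bounds of Lemma \ref{lem_nofocus}. There holds
\begin{equation}\label{residual}
\DD(u,\sigma W+w)-c\,\kappa*G-g=\sigma\Box W+E_1+E_2+E_3,
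\end{equation}
where
\begin{gather*}
E_1=\sum_j\sigma^jf_j(u)\,\E W^j-c\,\kappa*G,\qquad
E_2=\sum_j\sigma^j(f_j(u)-a_j)R_j,\\
E_3=f(u+\sigma W+w)-f(u+\sigma W).
\end{gather*}
The functions $f_j(u)$ are bounded in $L^1L^2$ in case (C), and in $Y^1$ in case (S). By Lemma \ref{lem_mean} we can fix $A$ so that $\norm{E_1}_Y\le\delta$ for large $\lambda$. Observe also that $E_3$ is the product of $w$ and a polynomial of degree $p-1$ in $u$, $\sigma W$ and $w$.

Consider case (C). By \eqref{sup_bounds} there is $C_A$ such that $\sum_j\norm{R_j}_{L^{18}(M)}\le C_A$ with probability at least $1/2$. On this event H\"older's inequality gives
\[
\norm{E_2}_{L^1L^2}\lesssim C_A\max_j\norm{f_j(u)-a_j}_{L^{9/8}L^{9/4}} .
\]
The functions $f_j(u)$ form a compact subset of $L^{9/8}L^{9/4}$. Using a finite net of trigonometric polynomials and a partition of unity, we choose $a_j$, independent of $\lambda$, so that $\norm{E_2}_Y\le\delta$ on the event. Moreover,
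\[
\norm{E_3}_{L^1L^2}\lesssim\norm w_{L^\infty}\big(1+\norm u_Z+\norm W_{L^\infty}+\norm w_{L^\infty}\big)^4\prec\lambda^{-1/10}.
\]

Consider case (S). We apply to $f_j(u)$ a bounded linear extension from $H^{3/2}(M)$ to the periodic space $H^{3/2}$, and let $a_j$ be the Fourier partial sum of order $\lambda^{2/5}$. Then $\norm{f_j(u)-a_j}_{L^2(M)}\lesssim\lambda^{-3/5}$ and $\norm{f_j(u)-a_j}_{H^1(M)}\lesssim1$. By \eqref{sup_bounds},
\[
\norm{E_2}_{Y^0}\prec\lambda^{-3/5},\qquad\norm{E_2}_{Y^1}\prec\lambda^{2/5}.
\]
The supremum norms of $u$, $W$ and $w$ are $\prec1$. Hence $\norm{E_3}_{Y^0}\prec\lambda^{-8/15}$, and up to a factor $\prec1$ the norm $\norm{\p_tE_3}_{Y^0}$ is at most
\[
\norm{\p_tw}_{L^2}+\norm w_{L^\infty}\norm{\p_tu}_{L^2}+\norm w_{L^2}\norm{\p_tW}_{L^\infty}\prec\lambda^{7/15}.
\]
Interpolation gives $\norm{E_2}_Y+\norm{E_3}_Y\prec\lambda^{s-8/15}$, and the exponent is negative.

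In both cases, for every large $\lambda$ there is thus a realization of $W$ such that $\norm{E_1+E_2+E_3}_Y\le3\delta$ on $\mathcal C$. By (P2) and \eqref{shift}, $\Box W$ lies within $O(N\lambda^{-3})=O(\lambda^{-1})$ of some $G'\in\NN$. We fix $\lambda$ so large that $\norm{\sigma(\Box W-G')}_Y\le\delta$. Lemma \ref{lem_compose} provides continuous $U'$ and $g'$ with
\[
\norm{\DD(u+\sigma W+w,U')+\sigma G'-g'}_Y\le\delta .
\]
By \eqref{cocycle} and \eqref{residual}, the function $U=\sigma W+w+U'$ satisfies
\[
\norm{\DD(u,U)-c\,\kappa*G-g-g'}_Y\le5\delta. \qedhere
\]
\end{proof}

\section{Sources along rays}

A pulse acts as a source along its entire path, whereas we want a source near a single point. To localize it, we use the sources already attained to modulate the amplitude of the next pulses.

\subsection{Beams}

A ray is \emph{regular} if, in bounded time intervals, it meets $\p\Omega$ only finitely often and always transversally. Fix a regular ray $\gamma$ with $\gamma(t_\pm)\in\omega\cap\Omega$, where $I=[t_-,t_+]\subset(0,T)$. Let $\UU\subset\Omega\times S^2$ be a small open neighbourhood of $(\gamma(t_-),\dot\gamma(t_-))$. The ray that starts from $\rho\in\UU$ at time $t_-$ has reflection times $t_1<\dots<t_n$ in $I$, and we put $t_0=t_-$ and $t_{n+1}=t_+$. On $[t_j,t_{j+1}]$ it agrees with an affine function $\ell_j:\R\to\R^3$ of velocity $\xi_j$. These objects are smooth in $\rho$.

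The map $\Phi_j^t(\rho)=(\ell_j(t),\xi_j)$ preserves the contact form $\xi\cdot dx$. Indeed, the form $\xi_j\cdot d\ell_j(t)$ on $\UU$ does not depend on $t$. It equals $\xi_j\cdot dx_j-dt_j$, where $x_j=\ell_j(t_j)$, and $\xi_j-\xi_{j-1}$ is normal to $\p\Omega$ at $x_j$. Consequently $\Phi_j^t$ preserves the measure $d\rho=dx\,d\xi$. After shrinking $\UU$, it is a diffeomorphism onto an open subset of $\R^3\times S^2$, and there are cutoffs, independent of $\rho$, with the following properties.
\begin{itemize}
\item[(R1)] $\vartheta_j\in C_0^\infty(\R)$ equals one near $[t_j,t_{j+1}]$. If $t\in I\cap\supp\vartheta_j$ and $t\notin[t_j,t_{j+1}]$, then $\ell_j(t)\notin\overline\Omega$.
\item[(R2)] $\vartheta\in C_0^\infty(t_-,t_+)$, and for $t\in I\cap\supp(1-\vartheta)$ all the rays lie in a fixed compact subset of $\omega\cap\Omega$.
\end{itemize}

For a bounded function $\mu$ on $I\times\UU$ we define the superposition of line sources
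\[
\II\mu(t,x)=\sum_{j=0}^n\vartheta_j(t)\int_{S^2}\mu\big(t,(\Phi_j^t)^{-1}(x,\xi)\big)\,d\xi,\qquad(t,x)\in I\times\Omega,
\]
the integrand being zero outside $\Phi_j^t(\UU)$. By (R1), this is the integral of $\mu(t,\cdot)$ over the rays that pass through $x$ at time $t$. Clearly $\norm{\II\mu}_{L^\infty}\lesssim\norm\mu_{L^\infty}$.

A \emph{weight} is a complex function $q$ on $I\times\UU$ that, for $t_j<t<t_{j+1}$, agrees with some $q_j\in C^\infty(\R\times\UU)$. Let $\mathcal S$ be the class of smooth functions of
\[
(\e,k,\rho,t,y)\in[0,1]\times(0,\infty)\times\UU\times\R\times\R^3
\]
whose derivatives of all orders decay rapidly in $y$, locally uniformly in the other variables. We allow $\rho$ to be restricted to an open subset of $\UU$. A \emph{beam} is a family of functions on $I\times\overline\Omega$ of the form
\begin{equation}\label{beam}
U=\sum_{j=0}^n\vartheta_j(t)\,e^{ik\theta_j/\e^2}\,U_j\Big(\e,k,\rho,t,\frac{x-\ell_j(t)}\e\Big),\qquad\theta_j=\xi_j\cdot(x-\ell_j(t)),
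\end{equation}
with $U_j\in\mathcal S$. Its \emph{leading profile} is $U_j|_{\e=0}$ for $t_j<t<t_{j+1}$. A family is \emph{negligible} if it is $O(\e^D)$ in $C^D$ for every $D$, locally uniformly in $(k,\rho)$. The $j$th term of a beam is negligible away from the line $x=\ell_j(t)$. The following lemma is proven in Appendix \ref{app_beams}.

\begin{lemma}\label{lem_beam}
There are a weight $\alpha$ and a symmetric matrix $H$ of weights, with $\alpha_j\ne0$ and $\im H_j>0$ everywhere, that have the following property. Let $a$ be a continuous weight, let $q=\p_ta/\bar\alpha$, and let $\UU'\Subset\UU$ be open. Then for $\rho\in\UU'$ there is a beam $U$ with leading profile $a\alpha e^{ikHy\cdot y/2}$ such that
\[
U|_\Gamma\quad\text{and}\quad\Box U-\II(q\,m_{\e,k,\rho})
\]
are negligible. Here the functions $m_{\e,k,\rho}\in C_0^\infty(\UU)$ are smooth in $\e>0$, $k$ and $\rho$, and are supported in a fixed compact set.
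\end{lemma}

\subsection{Saturation}

Let $\mathcal W$ be the complex vector space of locally bounded measurable functions $q$ on $I\times\UU$ such that $\II(qm)\in\NN_I+i\NN_I$ for all $m\in C_0^\infty(\UU)$. Define a positive weight $b$ by
\[
b_j=|\alpha_j|^{p-1}\det\big(\im H_j|_{\xi_j^\perp}\big)^{-1/2}.
\]

\begin{lemma}\label{lem_step}
Let $a$ be a real continuous weight. If $q=\p_ta/\bar\alpha\in\mathcal W$, then $ab\alpha\in\mathcal W$.
\end{lemma}
\begin{proof}
Let $m\in C_0^\infty(\UU)$ be a probability density, let $\rho$ be random with this density, and put $\lambda=\e^{-2}$. Let $U^{(1)}$ and $U^{(2)}$ be the beams of Lemma \ref{lem_beam} for the weights $1$ and $a$, with $\UU'\supset\supp m$. Subtracting a fixed linear extension of their traces, which is negligible, we make them vanish on $\Gamma$. Choose a nonzero $\hat\psi\in C_0^\infty(\R)$ supported in $|k-1|\le1/(2p+2)$, and write $\psi(z)=\int e^{ikz}\hat\psi(k)\,dk$. For $\beta\in\mathbb C$ set
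\[
P=\vartheta(t)\re\int\big(U^{(1)}\hat\psi(k)+\beta\,U^{(2)}(\hat\psi*\hat\psi)(k)\big)\,dk .
\]
Up to a negligible error, $P=\sum_jP^{[j]}$ according to \eqref{beam}. Let us verify (P1)--(P3).

We use the coordinates
\begin{equation}\label{coords}
x=\ell_j(t)+\e y+\e^2\theta\xi_j,\qquad y\in\xi_j^\perp,\ \theta\in\R .
\end{equation}
Each derivative in $(t,x)$ costs at most a factor $\lambda$, and integration by parts in $k$ gives decay in $\theta$. Hence
\begin{equation}\label{pulse_bound}
|\nabla^lP^{[j]}|\lesssim\lambda^l(1+|y|+|\theta|)^{-4}.
\end{equation}
For fixed $(t,\rho)$ we have $dx=\lambda^{-2}dy\,d\theta$. For fixed $(t,x)$ we have $d\rho=\lambda^{-2}dy\,d\theta\,d\xi_j$, since $\Phi_j^t$ preserves the measure. This proves (P1).

Up to a negligible error, $\Box P$ is the sum of $\vartheta\re\II(q\tilde m)$, for some $\tilde m\in C_0^\infty(\UU)$, and of terms that contain derivatives of $\vartheta$. The function $\vartheta\re\II(q\tilde m)$ is smooth. It belongs to $\NN_I$ because $q\in\mathcal W$ and, by (R2), the factor $\vartheta$ changes it only in $I\times\omega$. Also by (R2), the other terms agree up to a negligible error with smooth functions supported in $I\times\omega$. This proves (P2).

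Fix $(t,x)\in I\times\Omega$. By (R1), at most one $j$ satisfies both $\vartheta_j(t)\ne0$ and $\ell_j(t)\in\Omega$. Therefore products of two different terms $P^{[j]}(t,x)$ are $O(\e^D)$ for all $D$. We change variables from $\rho$ to $(y,\theta,\xi_j)$ in \eqref{coords}, and use \eqref{pulse_bound} and dominated convergence. This gives $\lambda^2\E P^p(t,x)\to\vartheta^p\II(Q_\beta m)(t,x)$, where for $t_j<t<t_{j+1}$
\[
Q_\beta(t,\rho)=\int_{\xi_j^\perp}\int_\R\big[\re\big(\alpha\psi(z)+\beta a\alpha\psi(z)^2\big)\big]^p\,d\theta\,dy,\qquad z=\theta+\tfrac12Hy\cdot y .
\]
The convergence is bounded by (P1), so (P3) holds.

Proposition \ref{prop_pulses} and (R2) show that $\II(Q_\beta m)\in\NN_I$. As probability densities span $C_0^\infty(\UU)$, we obtain $Q_\beta\in\mathcal W$ for all $\beta$. Now $Q_\beta$ is a polynomial in $\beta$ and $\bar\beta$, and so each of its coefficients lies in $\mathcal W$. The coefficient of $\bar\beta$ is
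\[
p\,2^{-p}\,a\bar\alpha\iint(\alpha\psi+\bar\alpha\bar\psi)^{p-1}\bar\psi^2\,d\theta\,dy .
\]
If $l+l'=p+1$, the spectrum of $\psi^l\bar\psi^{l'}$ in $\theta$ lies within $1/2$ of $l-l'$. Thus only $l=l'$ contributes, and the coefficient is a positive constant times $a\alpha|\alpha|^{p-1}\iint|\psi(z)|^{p+1}d\theta\,dy$. A translation in $\theta$ removes $\re H$, and a linear change of $y$ then shows that this is a positive constant times $ab\alpha$.
\end{proof}

\begin{lemma}\label{lem_local}
Let $t_*\in(t_-,t_+)$ and $x_*=\gamma(t_*)\in\Omega$. Then $(t_*,x_*)$ has a neighbourhood $\mathcal V$ such that $C_0^\infty(\mathcal V)\subset\NN$.
\end{lemma}
\begin{proof}
The function $r(t,\rho)=\int_{t_-}^tb|\alpha|^2\,dt'$ is a real continuous weight, and it is strictly increasing in $t$. Lemma \ref{lem_step} with $a=1$ gives $b\alpha\in\mathcal W$. Since $\p_t(r^l)/\bar\alpha=l\,r^{l-1}b\alpha$, induction gives $r^lb\alpha\in\mathcal W$ for all $l\ge0$.

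Let $j$ be the index of the segment of $\gamma$ that contains the time $t_*$. Let $\mu$ be real and continuous, with compact support in $\{(t,\rho):t_j<t<t_{j+1}\}$. Choose $m\in C_0^\infty(\UU)$ with $m\mu=\mu$. The finite sums $\sum_lm_l(\rho)r^l$, with $m_l$ smooth, form a self-adjoint algebra that contains the constants and separates the points of $I\times\supp m$. By the Stone--Weierstrass theorem they approximate the continuous function $\mu/(b\alpha)$ uniformly there. Multiplying by $mb\alpha$ and using that $\NN_I$ is closed, we get $\II\mu\in\NN_I$.

Let $\varsigma$ be a smooth probability density on $S^2$, supported close to $\dot\gamma(t_*)$, and let $F$ be smooth and supported close to $(t_*,x_*)$. Then $\mu(t,\rho)=F(t,\ell_j(t))\varsigma(\xi_j)$ is of the above kind, and $\II\mu=F$. Hence $F\in\NN$ by \eqref{shift}.
\end{proof}

\begin{proposition}\label{prop_slab}
Let $J\Subset(T_0/2,T-T_0/2)$ be an open interval. Then $\NN$ contains the closure in $Y$ of $H^1_0(J;L^2(\Omega))$.
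\end{proposition}
\begin{proof}
We use two classical facts. Under (A), each $(x,\xi)\in\Omega\times S^2$ determines a unique generalized ray $\gamma_{x,\xi}(t)$, which is continuous in $(t,x,\xi)$ and satisfies $\gamma_{x,-\xi}(t)=\gamma_{x,\xi}(-t)$, see \cite{MS} and \cite[Section 24.3]{H3}. For almost every $(x,\xi)$ this ray is regular \cite[Chapter 6]{CFS}.

Choose $T_1>T_0$ with $\overline J\subset[T_1/2,T-T_1/2]$, and put
\[
O_x=\{\xi\in S^2:\gamma_{x,\xi}(t)\in\omega\text{ for some }t\in(0,T_1/2)\}.
\]
This set is open. Applying (A) on $[-T_0/2,T_0/2]$ gives $O_x\cup(-O_x)=S^2$. As $S^2$ is connected, the open set $O_x\cap(-O_x)$ is nonempty. By Fubini's theorem, for almost every $x$ it contains the direction $\xi$ of a regular ray. For every $t_*\in\overline J$, the ray $t\mapsto\gamma_{x,\xi}(t-t_*)$ then meets $\omega\cap\Omega$ at times $0<t_-<t_*<t_+<T$, and Lemma \ref{lem_local} applies at $(t_*,x)$.

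By compactness of $\overline J$, the resulting neighbourhoods cover $\overline J\times\Omega'$ for an open set $\Omega'\subset\Omega$ of full measure. A partition of unity gives $C_0^\infty(J\times\Omega')\subset\NN$. This space is dense in $H^1_0(J;L^2(\Omega))$, and $\NN$ is closed.
\end{proof}

\section{Distributed control}

\subsection{The linearized problem}

We do not know that the linearized equation is controllable from $\omega$. It becomes so when sources in a finite element space are admitted.

\begin{lemma}\label{lem_lin}
Let $v\in X$, and let $J\Subset(0,T)$ be an open interval. There are a finite dimensional space $V_h\subset H^1_0(J;L^2(\Omega))$ and a bounded linear map
\[
L^1L^2\ni R\mapsto(w_R,F_R,g_R)\in(X^1\cap L^5L^{10})\times V_h\times Y^0_\omega
\]
such that $w_R$ has zero state at $t=0,T$ and
\[
(\Box+f'(v))w_R=R+F_R+g_R .
\]
In case (S) the map is also bounded from $Y^1$ to $X^2\times V_h\times Y^1_\omega$. In both cases $R\mapsto w_R$ is compact from $Y$ to $Z$.
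\end{lemma}
\begin{proof}
Write $L=\Box+f'(v)$. In both cases $f'(v)\in L^{5/4}L^{5/2}$, and
\begin{equation}\label{holder}
\norm{f'(v)w}_{L^1L^2}\le\norm{f'(v)}_{L^{5/4}L^{5/2}}\norm w_{L^5L^{10}} .
\end{equation}
We apply \eqref{strichartz} on finitely many intervals where the norm of $f'(v)$ is small. This gives solutions $w^-$ and $w^+$ of $Lw^\pm=R$, with zero state at $t=0$ and at $t=T$ respectively, which are bounded in $X^1\cap L^5L^{10}$ by $\norm R_{L^1L^2}$. Let $\zeta(t)$ be smooth, increasing from $0$ to $1$, with $\supp\zeta'\subset J$. Then
\[
L\big((1-\zeta)w^-+\zeta w^+\big)=R+\mathcal FR,\qquad\mathcal FR=[\Box,\zeta](w^+-w^-),
\]
and $\mathcal F:L^1L^2\to L^2(J\times\Omega)$ is bounded.

Take a quasi uniform simplicial mesh of size $h$ of the product of $J$ and a cube containing $\Omega$. Let $V_h$ consist of the restrictions to $J\times\Omega$ of the continuous piecewise affine functions that vanish for $t\in\p J$. Let $\pi_h$ be the orthogonal projection of $L^2(J\times\Omega)$ onto $V_h$. The function
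\[
w=(1-\zeta)w^-+\zeta w^+-\K(1-\pi_h)\mathcal FR
\]
has zero state at $t=0,T$, and
\[
Lw=(1-\mathcal E_h)R+\pi_h\mathcal FR+g,\qquad\mathcal E_h=f'(v)\K(1-\pi_h)\mathcal F,\qquad g\in Y^0_\omega .
\]

The operator $f'(v)\K:L^2(M)\to L^1L^2$ is compact. Indeed, this follows from Rellich's theorem for a bounded potential, and then in general from \eqref{holder} by approximation. If $F_h$ is bounded in $L^2(J\times\Omega)$, then $(1-\pi_h)F_h$ tends weakly to zero as $h\to0$, being orthogonal to $V_h$. Hence $\norm{\mathcal E_h}\to0$ on $L^1L^2$. We fix $h$ with $\norm{\mathcal E_h}\le1/2$, and apply the construction to $(1-\mathcal E_h)^{-1}R$ in place of $R$.

In case (S) we have $f'(v)\in L^\infty(M)$ and $\p_tf'(v)\in L^\infty L^6$, so multiplication by $f'(v)$ maps $X^1$ to $Y^1$. Thus $\mathcal E_h$ maps $L^1L^2$ to $Y^1$, and $(1-\mathcal E_h)^{-1}=1+\mathcal E_h(1-\mathcal E_h)^{-1}$ is bounded on $Y^1$. For $R\in Y^1$, the estimate \eqref{energy2} bounds $w^\pm$ in $X^2$, and hence $\mathcal FR$ in $Y^1$. As $V_h\subset Y^1$, Lemma \ref{lem_hum} gives the asserted regularity.

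It remains to prove compactness. In case (C), bounded subsets of $X^1\cap L^5L^{10}$ are precompact in $L^1(M)$, and therefore in $L^{9/2}L^9$ by interpolation. In case (S), interpolation between $Y^0$ and $Y^1$ shows that the unit ball of $Y^s$ is mapped to a bounded subset of
\[
H^{1+s}(M)\cap L^\infty(0,T;H^{1+s}(\Omega))\cap X^1 .
\]
As $1+s>3/2$, such a set is precompact in $H^{3/2}(M)$ and, by the Arzel\`a--Ascoli theorem, in $C(\overline M)$.
\end{proof}

\subsection{The nonlinear problem}

\begin{theorem}\label{th_main}
Assume \textup{(A)}, and consider either of the cases \textup{(C)} and \textup{(S)}. Let $T_0/2<t_*<T-T_0/2$. Let $v^-$ be a trajectory on $[0,t_*]$ and $v^+$ a trajectory on $[t_*,T]$. Then there is a trajectory on $[0,T]$ that has the state of $v^-$ at $t=0$ and the state of $v^+$ at $t=T$.
\end{theorem}
\begin{proof}
We continue $v^\pm$, with controls $g^\pm$, over a small interval $J\ni t_*$ as in Proposition \ref{prop_slab}. With $\zeta$ as in the previous proof, set
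\[
v=(1-\zeta)v^-+\zeta v^+,\qquad g_*=(1-\zeta)g^-+\zeta g^+,\qquad F_*=\Box v+f(v)-g_* .
\]
The function $v\in X$ has the required states at $t=0,T$. The residual $F_*$ vanishes for $t$ outside a compact subset of $J$. It lies in $L^1L^2$ in case (C), and in $Y^1$ in case (S). Let $V_h$ be given by Lemma \ref{lem_lin}. Proposition \ref{prop_slab} shows that $F_*\in\NN$ and $V_h\subset\NN$.

Put $\mathcal Q(w)=f(v+w)-f(v)-f'(v)w$. For $R$ and $R'$ in the unit ball of $Y$,
\[
\norm{\mathcal Q(w_R)-\mathcal Q(w_{R'})}_Y\lesssim(\norm R_Y+\norm{R'}_Y)\norm{R-R'}_Y .
\]
This follows from H\"older's inequality in $L^5L^{10}$ in case (C), and from the algebra property of $Z$ in case (S). We fix $\delta>0$ so that $R\mapsto\mathcal Q(w_R)$ has Lipschitz constant at most $1/2$ on the closed ball $B\subset Y$ of radius $2\delta$.

The closure $\mathcal C$ of $\{(w_R,F_R):R\in B\}$ in $Z\times V_h$ is compact. By Lemma \ref{lem_compose} there are continuous maps $U:\mathcal C\to\mathcal X$ and $g:\mathcal C\to Y^1_\omega$ such that
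\[
E(w,F)=\DD(v+w,U(w,F))+F_*+F-g(w,F)
\]
satisfies $\norm E_Y\le\delta$ on $\mathcal C$. Thus $R\mapsto-\mathcal Q(w_R)$ is a contraction on $B$, the map $R\mapsto-E(w_R,F_R)$ is continuous with precompact range, and any sum of their values lies in $B$. Under these conditions Krasnoselskii's theorem \cite[Section 4.4]{Smart} gives $R\in B$ with
\begin{equation}\label{fixed}
R+\mathcal Q(w_R)+E(w_R,F_R)=0 .
\end{equation}
Let $u=v+w_R+U(w_R,F_R)$. It has the same states as $v$ at $t=0,T$, and
\begin{align*}
\Box u+f(u)&=(F_*+g_*)+\big(R+F_R+g_R+\mathcal Q(w_R)\big)+(E-F_*-F_R+g)\\
&=g_*+g_R+g .
\end{align*}
This finishes the proof in case (C). In case (S), both $\mathcal Q(w_R)$ and $E(w_R,F_R)$ belong to $Y^1$, because $Z\subset Y^1$. Hence $R\in Y^1$ by \eqref{fixed}, and Lemma \ref{lem_lin} gives $w_R\in X^2$ and $g_R\in Y^1_\omega$.
\end{proof}

The supercritical statements in the introduction follow from case (S). We take $t_*=T/2$ or, for the last of them, $t_*$ close to $T_0/2$ and $v^+=0$.

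\begin{theorem}\label{th_crit}
Assume \textup{(A)} and let $f(u)=u^5$. For all $(u_0,u_1)$ and $(z_0,z_1)$ in $H^1_0(\Omega)\times L^2(\Omega)$ there is $g\in L^2((0,T)\times\omega)$ such that the solution $u\in X^1\cap L^5L^{10}$ of \eqref{nlw} satisfies \eqref{target}.
\end{theorem}
\begin{proof}
By Burq, Lebeau and Planchon \cite{BLP}, every state in $H^1_0(\Omega)\times L^2(\Omega)$ generates a global solution of $\Box v+v^5=0$ that lies in $X^1\cap L^5L^{10}$ on bounded time intervals. We apply Theorem \ref{th_main}, in case (C), to the solutions with the given states at $t=0$ and $t=T$.
\end{proof}

\begin{remark}
The time cannot be shortened in general. If $\Omega$ is the unit ball and $\omega=\{r<|x|\le1\}$, then (A) holds for every $T>2r$. For $T<2r$, finite speed of propagation shows that $u$ is determined near $(T/2,0)$ by the initial state, and also by the final state. Hence the two cannot be prescribed independently. In the same geometry, take $f(u)=-u^p$ and data that are large and constant on $|x|\le r$. The solution then blows up before any control reaches the origin, so the existence of $v^\pm$ must be assumed in Theorem \ref{th_main}.
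\end{remark}

\section{Conclusion}

We have shown that criticality of the nonlinearity is no obstacle to exact control in the geometric control time. The defocusing quintic equation is globally controllable in the energy space. For higher odd degrees, two strong states can be joined exactly when each admits a trajectory on its half of the time interval.

The argument has limitations. It gives no useful bound for the cost of the control, and it does not decide whether supercritical defocusing solutions exist up to $T/2$. The nonlinearity is polynomial, which lets us separate the background from the pulses. Finally, the exponents in Lemma \ref{lem_nofocus} are specific to three dimensions, where one correction brings the remainder into $L^\infty$. Higher dimensions would require further corrections.

\appendix

\section{Continuum estimates}

A finite energy solution with $w|_\Gamma=0$ satisfies
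\begin{equation}\label{strichartz}
\norm w_{X^1}+\norm w_{L^5L^{10}}\lesssim\norm{(w,\p_tw)|_{t=0}}_{H^1_0\times L^2}+\norm{\Box w}_{L^1L^2},
\end{equation}
by the energy estimate, \cite[Theorem 1.1]{BSS} and Duhamel's formula, see also \cite{BLP}. If its initial state is zero, then the energy estimate for $\p_tw$ and elliptic regularity give
\begin{equation}\label{energy2}
\norm w_{X^2}\lesssim\norm{\Box w}_{Y^1}.
\end{equation}

The regularity of the HUM control is due to Dehman and Lebeau \cite{DL} and Ervedoza and Zuazua \cite{EZ}. We include a proof of the version that we use.

\begin{lemma}\label{lem_hum}
There is a bounded linear operator $\K:L^1L^2\to X^1\cap L^5L^{10}$ such that $\K R$ has zero state at $t=0,T$, and $R\mapsto\Box\K R-R$ is bounded from $L^1L^2$ to $Y^0_\omega$. Moreover, $\K:Y^1\to\mathcal X$ is bounded. For every integer $k\ge0$ and all $R\in H^k(M)$ that vanish near $t=0,T$,
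\begin{equation}\label{hum_reg}
\norm{\K R}_{H^{k+1}(M)}\lesssim\norm R_{H^k(M)} .
\end{equation}
\end{lemma}
\begin{proof}
Let $S(t)$ be the unitary wave group on $H^1_0(\Omega)\times L^2(\Omega)$, and let $\mathcal H^k$ be the domain of the $k$th power of its generator. By (A) and \cite{BLR}, see also \cite{LLTT}, there are nonnegative $\chi_0\in C_0^\infty(0,T)$ and $\chi_1\in C^\infty(\overline\Omega)$, with $\supp\chi_1\subset\omega$, such that the energy of every free wave $\phi$ is bounded by a constant times $\int_M\chi_0\chi_1|\p_t\phi|^2$. Writing $\mathsf B(\phi_0,\phi_1)=(0,\chi_1\phi_1)$, this says that the self-adjoint operator
\[
\Lambda=\int_\R\chi_0(t)S(-t)\mathsf BS(t)\,dt
\]
is coercive. The family
\[
\Lambda_\tau=S(\tau)\Lambda S(-\tau)=\int_\R\chi_0(t+\tau)S(-t)\mathsf BS(t)\,dt
\]
is smooth in the operator norm, and so is $\Lambda_\tau^{-1}$. Differentiating $S(\tau)\Lambda^{-1}=\Lambda_\tau^{-1}S(\tau)$, we see that $\Lambda^{-1}$ is bounded on every $\mathcal H^k$.

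Given $R$, define $\Phi$ and $g$ by
\[
\Phi=\int_0^TS(-t)(0,R(t))\,dt,\qquad(0,g(t))=-\chi_0(t)\mathsf BS(t)\Lambda^{-1}\Phi .
\]
Let $w=\K R$ solve $\Box w=R+g$ with zero initial state. Its final state is zero by Duhamel's formula, and \eqref{strichartz} gives the first bounds. If $R\in Y^1$, integration by parts shows that $\Phi\in\mathcal H^1$. Then $g\in Y^1$, and \eqref{energy2} applies.

If $R\in H^k(M)$ vanishes near $t=0,T$, then $k$ integrations by parts give $\Phi\in\mathcal H^k$, and so $g\in H^k(M)$. As $R+g$ vanishes near $t=0$, the energy estimate bounds $\p_t^jw$ in $X^1$ for $j\le k$. We apply elliptic regularity to $\Delta\p_t^jw=\p_t^{j+2}w-\p_t^j(R+g)$, successively for $j=k-1,\dots,0$. This bounds $\p_t^jw$ in $L^2(0,T;H^{k+1-j}(\Omega))$ and proves \eqref{hum_reg}.
\end{proof}

\section{Beams reflected at the boundary}\label{app_beams}

We begin with a rule for substitutions, in which the decaying variable $y$ may have any dimension. Let $\Theta$ be a diffeomorphism between neighbourhoods of the origin, with $\Theta(0)=0$. Let $\varphi$ and $\tau$ be real and smooth on its domain, with $\varphi(0)=0$ and $d\varphi(0)=0$, and let $\chi$ be smooth and compactly supported there. All of these may depend smoothly on parameters. If $V\in\mathcal S$, then
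\begin{equation}\label{subst}
\chi(\e y)\,e^{ik\varphi(\e y)/\e^2}\,V\big(\e,k,\rho,\tau(\e y),\Theta(\e y)/\e\big)\in\mathcal S .
\end{equation}
Indeed, extend $\Theta$, $\varphi$ and $\tau$ from a neighbourhood of $\{0\}\cup\supp\chi$ to compactly supported smooth functions. By Taylor's formula, $\Theta(\e y)/\e$ and $\varphi(\e y)/\e^2$ are smooth up to $\e=0$, and their derivatives grow polynomially in $y$. Moreover, $|\Theta(\e y)/\e|\gtrsim|y|$ when $\e y\in\supp\chi$. At $\e=0$, the function \eqref{subst} equals $\chi(0)e^{ik\varphi''(0)y\cdot y/2}V(0,k,\rho,\tau(0),\Theta'(0)y)$.

\begin{proof}[Proof of Lemma \ref{lem_beam}]
We suppress $k$ and $\rho$ from the notation.

\emph{Step 1: forced beams.} Let $\Delta_j$ be the Laplacian in $y$ along $\xi_j^\perp$. Apart from negligible terms that contain derivatives of $\vartheta_j$, the operator $-\e^2\Box$ acts on the $j$th profile in \eqref{beam} as
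\begin{equation}\label{conj}
2ik\p_t+\Delta_j+2\e\,\xi_j\cdot\nabla_y\p_t-\e^2\p_t^2 .
\end{equation}
The trace of a beam on $\Gamma$ is negligible away from the points $(t_j,x_j)$, $1\le j\le n$. Near such a point only the terms $j-1$ and $j$ matter. By transversality, $x-\ell_j(t)$ and $x-\ell_{j-1}(t)$ are two systems of coordinates on $\Gamma$ there. The differential at the origin of the transition map from the first to the second is the reflection $O_j$ in the tangent plane of $\p\Omega$ at $x_j$. The function
\[
\varphi_j=\theta_{j-1}-\theta_j=(\xi_{j-1}-\xi_j)\cdot(x-x_j)
\]
on $\Gamma$ vanishes to second order at $(t_j,x_j)$. Let $B_j$ be its quadratic Taylor polynomial in the first system. As $\varphi_j$ is independent of $t$, the form $B_j(y)$ depends only on the projection of $y$ to $\xi_j^\perp$.

Let $F$ be a beam with profiles $F_j$. We seek a beam $U$ such that $\e^2\Box U+F$ and $U|_\Gamma$ are negligible, and we expand $U_j\sim\sum_l\e^lU_{j,l}$. By \eqref{conj} and \eqref{subst}, the conditions at order zero are
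\begin{equation}\label{profile}
(2ik\p_t+\Delta_j)U_{j,0}=F_j|_{\e=0},\qquad U_{j,0}(t_j,y)=-e^{ikB_j(y)}U_{j-1,0}(t_j,O_jy).
\end{equation}
At order $l$ we get the same equations for $U_{j,l}$, with inhomogeneous terms that are Schwartz functions determined by $F$ and by the lower orders. The Schr\"odinger group preserves the Schwartz class, with smooth dependence on the parameters. We may therefore prescribe $U_{0,l}$ at $t=t_-$, and solve successively in $j$ and $l$. Borel's lemma gives $U_j\in\mathcal S$ with these Taylor coefficients. The profiles of the errors are then flat at $\e=0$, so the errors are negligible.

Let $\Psi_j$ solve \eqref{profile} with $F=0$ and $\Psi_0(t_-,y)=e^{-k|y|^2/2}$. Then $\Psi_j=\alpha_je^{ikH_jy\cdot y/2}$, with $\alpha_j$ and $H_j$ independent of $k$. To see this, let $H_j=i$ on $\R\xi_j$, and define the block $H_j^\perp$ on $\xi_j^\perp$ and the amplitude by
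\[
H_j^\perp(t)=\big(H_j^\perp(t_j)^{-1}+t-t_j\big)^{-1},\qquad\p_t\alpha_j=-\tfrac12\alpha_j\operatorname{tr}H_j^\perp .
\]
At $t=t_j$ we have $H_j=O_jH_{j-1}O_j+B_j''$ and $\alpha_j=-\alpha_{j-1}$. These operations preserve the conditions $\im H_j>0$ and $\alpha_j\ne0$. This defines $\alpha$ and $H$.

\emph{Step 2: a superposition of line sources that is a beam.} On $\Phi_j^t(\UU)$ we use the coordinates $(y,\eta)\in\R^3\times\xi_j^\perp$, centred at $\Phi_j^t(\rho)$ and given by
\[
x=\ell_j(t)+\e y,\qquad\xi=(1-\e^2|\eta|^2)^{1/2}\xi_j+\e\eta .
\]
They are valid when $\UU$ is small. Define the Schwartz functions
\[
\nu_j(t,y,\eta)=\Big(\frac k{2\pi}\Big)^2\int_{\xi_j^\perp}\Psi_j(t,y+z)\overline{\Psi_j(t,z)}\,e^{-ik\eta\cdot z}\,dz .
\]
Let $\chi\in C_0^\infty(\UU)$ equal one on $\UU'$. Using the coordinates for $j=0$ and $t=t_-$, we set
\[
\tilde m=\chi\,\e^{-2}e^{ik\theta_0/\e^2}\nu_0(t_-,y,\eta)\in C_0^\infty(\UU),
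\]
and we define $\tilde\nu_j$ by
\[
\tilde m\circ(\Phi_j^t)^{-1}=\e^{-2}e^{ik\theta_j/\e^2}\,\tilde\nu_j(\e,t,y,\eta).
\]
At the centre of the coordinates, the differential of $\theta_j(t,\cdot)$ is the contact form. As $\Phi_j^t$ preserves this form, the function $\theta_0(t_-,\cdot)\circ(\Phi_j^t)^{-1}-\theta_j(t,\cdot)$ vanishes to second order there. Thus $\tilde\nu_j\in\mathcal S$ by \eqref{subst}, with $(y,\eta)$ as the decaying variable.

We claim that $\tilde\nu_j|_{\e=0}=\nu_j$. The function $\tilde m\circ(\Phi_j^t)^{-1}$ is annihilated by $\p_t+\xi\cdot\nabla_x$. Letting $\e\to0$, we see that $\tilde\nu_j|_{\e=0}$ solves
\begin{equation}\label{kinetic}
\big(\p_t+\eta\cdot\nabla_y-\tfrac{ik}2|\eta|^2\big)\tilde\nu_j=0 .
\end{equation}
Next consider a ray that is reflected at the point of $\Gamma$ where $x-\ell_j(t)=\e y$. Write its outgoing and incoming directions as $\xi_j+\e\eta+O(\e^2)$ and $\xi_{j-1}+\e\eta^-+O(\e^2)$. By the law of reflection, they define the same form $\xi\cdot dx$ on $\Gamma$. Since $(\xi_{j-1}-\xi_j)\cdot dx=d\varphi_j$, the terms of order $\e$ give $\eta=O_j\eta^-+\nabla B_j(y)$. The density $\tilde m$ is constant along the ray, and hence at $\e=0$
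\begin{equation}\label{kinetic_bd}
\tilde\nu_j(t_j,y,\eta)=e^{ikB_j(y)}\,\tilde\nu_{j-1}\big(t_j,O_jy,O_j(\eta-\nabla B_j(y))\big).
\end{equation}

Equations \eqref{kinetic}--\eqref{kinetic_bd} and the value at $t=t_-$ determine $\tilde\nu_j|_{\e=0}$, so it is enough to check that $\nu_j$ satisfies them. On $\Psi_j(t,y+z)\overline{\Psi_j(t,z)}$ the derivative $\p_t$ acts as $\frac i{2k}(2\nabla_y\cdot\nabla_z-\Delta_z)$. The Fourier transform replaces $\nabla_z$ by $ik\eta$, and this gives \eqref{kinetic}. The reflection rule in \eqref{profile} and the identity $B_j(y+z)-B_j(z)=B_j(y)+\nabla B_j(y)\cdot z$ give \eqref{kinetic_bd}. The claim follows.

Now $d\xi=\e^2(1-\e^2|\eta|^2)^{-1/2}d\eta$, and $q_j(t,(\Phi_j^t)^{-1}(x,\xi))$ is a smooth function of $(\e y,\e\eta)$. Using \eqref{subst} and integrating in $\eta$, we conclude that $\II(q\tilde m)$ is a beam. By Fourier inversion, its leading profile is
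\[
q_j\int_{\xi_j^\perp}\nu_j\,d\eta=q_j\,\overline{\Psi_j(t,0)}\,\Psi_j(t,y)=(\p_ta)\Psi_j .
\]

\emph{Step 3: conclusion.} We apply Step 1 with $F=2ik\,\II(q\tilde m)$ and $U_{0,0}=a\Psi_0$ at $t=t_-$. As $a$ is continuous across the reflections, $a\Psi_j$ solves \eqref{profile} on $[t_j,t_{j+1}]$. It is therefore the leading profile of $U$, and the lemma holds with $m_{\e,k,\rho}=-2ik\e^{-2}\tilde m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.}, 7, 2005.

\bibitem{BLR} C. Bardos, G. Lebeau, and J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.}, 30, 1992.

\bibitem{BSS} M. Blair, H. Smith, and C. Sogge. Strichartz estimates for the wave equation on manifolds with boundary. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26, 2009.

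\bibitem{Bourgain} J. Bourgain. Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.}, 176, 1996.

\bibitem{BV} T. Buckmaster and V. Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.}, 189, 2019.

\bibitem{BDP} R. Buffe, A. Duca, and H. Parada. Saturation on compact manifolds via Stone--Weierstrass type theorem, and forced nonlinear PDEs. arXiv:2610.29914, 2026.

\bibitem{Burkholder} D. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.}, 1, 1973.

\bibitem{BFMO} E. Burman, A. Feizmohammadi, A. M\"unch, and L. Oksanen. Spacetime finite element methods for control problems subject to the wave equation. arXiv:2109.07890, 2021.

\bibitem{BLP} N. Burq, G. Lebeau, and F. Planchon. Global existence for energy critical waves in 3-D domains. \emph{J. Amer. Math. Soc.}, 21, 2008.

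\bibitem{BT} N. Burq and N. Tzvetkov. Random data Cauchy theory for supercritical wave equations I: local theory. \emph{Invent. Math.}, 173, 2008.

\bibitem{CFS} I. Cornfeld, S. Fomin, and Ya. Sinai. \emph{Ergodic theory}. Springer, 1982.

\bibitem{Coron} J.-M. Coron. \emph{Control and nonlinearity}. Amer. Math. Soc., 2007.

\bibitem{CT} J.-M. Coron and E. Tr\'elat. Global steady-state stabilization and controllability of 1D semilinear wave equations. \emph{Commun. Contemp. Math.}, 8, 2006.

\bibitem{DL} B. Dehman and G. Lebeau. Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time. \emph{SIAM J. Control Optim.}, 48, 2009.

\bibitem{DLZ} B. Dehman, G. Lebeau, and E. Zuazua. Stabilization and control for the subcritical semilinear wave equation. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 36, 2003.

\bibitem{EZ} S. Ervedoza and E. Zuazua. A systematic method for building smooth controls for smooth data. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 14, 2010.

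\bibitem{FYZ} X. Fu, J. Yong, and X. Zhang. Exact controllability for multidimensional semilinear hyperbolic equations. \emph{SIAM J. Control Optim.}, 46, 2007.

\bibitem{H3} L. H\"ormander. \emph{The analysis of linear partial differential operators III}. Springer, 1985.

\bibitem{JMR} J.-L. Joly, G. M\'etivier, and J. Rauch. Diffractive nonlinear geometric optics with rectification. \emph{Indiana Univ. Math. J.}, 47, 1998.

\bibitem{JL} R. Joly and C. Laurent. A note on the semiglobal controllability of the semilinear wave equation. \emph{SIAM J. Control Optim.}, 52, 2014.

\bibitem{KLU} Y. Kurylev, M. Lassas, and G. Uhlmann. Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations. \emph{Invent. Math.}, 212, 2018.

\bibitem{Laurent} C. Laurent. On stabilization and control for the critical Klein--Gordon equation on a 3-D compact manifold. \emph{J. Funct. Anal.}, 260, 2011.

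\bibitem{LL} C. Laurent and C. Loyola. Global propagation of analyticity and unique continuation for semilinear conservative PDEs. arXiv:2602.11240, 2026.

\bibitem{LLTT} J. Le Rousseau, G. Lebeau, P. Terpolilli, and E. Tr\'elat. Geometric control condition for the wave equation with a time-dependent observation domain. \emph{Anal. PDE}, 10, 2017.

\bibitem{LLZ} Z. Liao, Q. L\"u, and X. Zhang. Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk. arXiv:2610.25327, 2026.

\bibitem{MS} R. Melrose and J. Sj\"ostrand. Singularities of boundary value problems I, II. \emph{Comm. Pure Appl. Math.}, 31, 1978, and 35, 1982.

\bibitem{Perrin} T. Perrin. Local controllability around a regular solution and null-controllability of scattering solutions for semilinear wave equations. arXiv:2312.06373, 2023.

\bibitem{Ralston} J. Ralston. Gaussian beams and the propagation of singularities. In \emph{Studies in partial differential equations}, MAA Stud. Math. 23, 1982.

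\bibitem{Shirikyan} A. Shirikyan. Exact controllability in projections for three-dimensional Navier--Stokes equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 24, 2007.

\bibitem{Smart} D. Smart. \emph{Fixed point theorems}. Cambridge Univ. Press, 1974.

\bibitem{ZZ} X. Zhang and E. Zuazua. Exact controllability of the semi-linear wave equation. In \emph{Unsolved problems in mathematical systems and control theory}, pages 173--178. Princeton Univ. Press, 2004.

\bibitem{Z93} E. Zuazua. Exact controllability for semilinear wave equations in one space dimension. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 10, 1993.

\end{thebibliography}
\end{document}
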